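# Wilks' phenomenon for quantiles in deconvolution with unknown error distribution

Claude

*Autonomous unpublished manuscript*

**Abstract.** Confidence intervals for a quantile of a random variable observed with additive noise are constructed from the nonparametric likelihood. For ordinary smooth errors of any real degree $\beta>1$, the likelihood ratio statistic converges to a law that depends on $\beta$ alone. For every $\beta$ this law is stochastically dominated by $\chi^2_1$. The classical critical value therefore gives asymptotically valid intervals without a bandwidth, a bias correction or a variance estimate. Near the quantile, the latent density only has to be continuous and positive, and under this condition the length $n^{-1/(2\beta+1)}$ of the intervals is optimal. The error density may be estimated from a second sample, which need not be independent of the first.

*Keywords:* confidence interval; deconvolution; Gaussian isoperimetry; likelihood ratio; nonparametric maximum likelihood; obstacle problem; quantile

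## 1. Introduction

Consider i.i.d. observations
$$Y_j=X_j+\varepsilon_j,\qquad j=1,\dots,n,$$
where $X_j$ has an unknown law $\mu$ with distribution function $F$, and the independent error $\varepsilon_j$ has density $g$. We assume that the characteristic function $\varphi$ of $g$ decays like $|u|^{-\beta}$. For $\tau\in(0,1)$, we want a confidence interval for the $\tau$-quantile $q$ of $\mu$.

Point estimation is well understood through the work of Fan [13], Hall and Lahiri [18] and Dattner, Goldenshluger and Juditsky [8]. Dattner, Reiß and Trabs [9] showed that a plug-in kernel estimator attains the rate $n^{-(\alpha+1)/(2\alpha+2\beta+1)}$ for $\alpha$-Hölder densities and $\beta>1/2$, even if $g$ is estimated from a dependent sample. Attaching a margin of error to such an estimate is harder. Outside the $\sqrt n$-regime $\beta<1/2$ of Söhl and Trabs [24], one undersmooths, as in Bissantz et al. [7] and Adusumilli et al. [1], or one works with worst cases over a specified class, as in Ignatiadis and Wager [19].

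Without noise, the nonparametric likelihood gives an interval that needs no tuning. We study the same construction with noise. Let $\hat g$ be $g$ or an estimate of it, and put
$$\Lambda_n(\nu)=\sum_{j=1}^n\log(\hat g*\nu)(Y_j),\qquad T_n(x)=2\Big(\sup_\nu\Lambda_n(\nu)-\sup_{\nu:\ x\text{ is a }\tau\text{-quantile of }\nu}\Lambda_n(\nu)\Big),$$
where $\nu$ runs through all probability measures on $\mathbb R$. The first supremum is attained by the estimator of Kiefer and Wolfowitz [20]. The proposed interval is $\{x:T_n(x)\le c\}$, and the question is whether some $c$ works without knowledge of $\mu$.

For $\sqrt n$-estimable parameters, $\chi^2$ limits are given by Murphy and van der Vaart [22]. Banerjee and Wellner [5] discovered a different pivotal limit for monotone functions; see also [4, 15]. That setting corresponds to $\beta=1$. Convexity constraints correspond to $\beta=2$. There, Doss and Wellner [12] obtained a pivotal limit for the mode of a log-concave density, Doss [11] conjectured one for the value of a concave regression function, and Deng, Han and Sen [10] constructed pivots of another kind. Local limits of the estimator itself go back to [17] and [16] in these two cases. For larger integers, the theory of Balabdaoui and Wellner [3] rests on a spline conjecture that was disproved in [2]. For Laplace errors, global rates are derived in [23, 27]. We know of no likelihood ratio theorem for latent quantiles with $\beta>1$.

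In Section 2 we prove that $T_n(q)$ converges to a law depending only on $\beta$, for every real $\beta>1$, and that this law is dominated by $\chi_1^2$. The statistic is written as an integral over a Lagrange multiplier, which reduces it to a local problem. That problem is an obstacle problem of order $2\beta$, and we control it by an energy iteration of the Caccioppoli–Campanato type familiar from elliptic regularity theory [14]. The $\chi^2_1$ bound comes from Gaussian isoperimetry. Section 3 treats the coverage and length of the intervals and gives a lower bound. Section 4 contains the proofs.

## 2. Limit of the likelihood ratio

### 2.1. Setting

Write $\mathcal F\psi(u)=\int e^{iux}\psi(x)\,dx$. Fix $1<\beta_-\le\beta_+$, $\delta\in(0,1)$ and constants $C_0,C_1,\dots$. Let $\mathcal G$ be the class of probability densities $g$ for which $\varphi=\mathcal Fg$ is smooth and, for some index $\beta\in[\beta_-,\beta_+]$:

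1. $|\varphi(u)|\ge C_0^{-1}(1+|u|)^{-\beta}$ and $|\varphi^{(j)}(u)|\le C_j(1+|u|)^{-\beta-j}$ for all $j\ge0$;
2. $|u\varphi'(u)/\varphi(u)+\beta|\le C_0|u|^{-\delta}$ for $|u|\ge1$;
3. on $[-\delta,\delta]$, $g$ is the sum of two nonnegative monotone functions.

Condition 1 is a Mihlin-type condition as in [9, 24], imposed here on all derivatives. It places the singularity of $g$ at the origin. By condition 2, $u^\beta\varphi(u)\to\kappa e^{i\vartheta}$ as $u\to\infty$, for some $\kappa>0$ and $\vartheta\in\mathbb R$. Condition 3 holds for small $\delta$ if $g(0)>0$, or if $g$ is monotone on each side of $0$ near $0$. Examples are the Laplace law, gamma and bilateral gamma laws of total shape $\beta>1$, and sums of at least two independent exponential variables.

Throughout, $g\in\mathcal G$ is fixed and has index $\beta$. Choose $\zeta\in(0,1)$, a function $w$ with $w(0+)=0$, and $\gamma\ge3$ with $\gamma>3/(2\beta-2)$. Let $\mathcal C=\mathcal C(\zeta,\gamma,w)$ consist of the laws $\mu$ with $\int|x|^\gamma d\mu\le1/\zeta$ that have, on $[q-\zeta,q+\zeta]$, a density $f$ satisfying
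$$\zeta\le f\le1/\zeta,\qquad |f(x)-f(q)|\le w(|x-q|).$$
Elsewhere $\mu$ may have atoms or gaps.

**Assumption A.** The working density $\hat g$ is a random element of $\mathcal G$. Uniformly over $\mathcal C$, its Kolmogorov distance from $g$ is $O_P(n^{-a})$ for some $a>a_*:=(\beta\vee2)/(2\beta+1)$.

No independence between $\hat g$ and $(Y_j)$ is required, and the index $\hat\beta$ of $\hat g$ may differ from $\beta$. Given $m$ i.i.d. observations from $g$, one may take an element of $\mathcal G$ that minimizes the Kolmogorov distance to their empirical law up to $m^{-1/2}$. Its error is $O_P(m^{-1/2})$, so $m\ge n^{2a}$ suffices. For $\beta>3/2$ this allows $m=n$.

**Lemma 2.1.** *Under Assumption A there is $a>a_*$ such that, for every $c>0$,*
$$\|\hat g-g\|_1+\sup_{|z|\ge c}|\hat g(z)-g(z)|=O_P(n^{-a}).$$
*With probability tending to one, $n^{\hat\beta-\beta}$ lies between two positive constants.*

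With $p=g*\mu$, $p_0=p(q)$ and $f_0=f(q)$, the local scale of the problem is
$$h=\Big(\frac{p_0}{n\kappa^2f_0^2}\Big)^{1/(2\beta+1)}.$$
It appears only in the analysis.

### 2.2. The limit problem

Translate so that $q=0$. Let $H_\lambda=\mathbf 1_{(-\infty,0)}$ for $\lambda\ge0$ and $H_\lambda=\mathbf 1_{(-\infty,0]}$ for $\lambda<0$. Let $\hat\mu^\lambda$ be a measurably chosen maximizer in
$$G_n(\lambda)=\max_\nu\Big\{\Lambda_n(\nu)-\lambda\,\frac{\nu(H_\lambda)-F(0)}{f_0h}\Big\},\qquad\text{and put}\quad S_n(\lambda)=\frac{\hat\mu^\lambda(H_\lambda)-F(0)}{f_0h}.\tag{2.1}$$
The function $S_n$ is nonincreasing, and convex duality will give
$$T_n(q)=2\sup_\lambda\int_0^\lambda S_n.$$
Thus two fitted densities never have to be compared far from $q$. It is enough to find the limit of $S_n$.

Let $|\partial|^d$ be the Fourier multiplier with symbol $|u|^d$, and let $A$ be the one with symbol $|u|^{2\beta}/(iu)$. Let $Z$ be the centred Gaussian linear process on test functions with $\mathbb EZ(\psi)^2=\||\partial|^{\beta-1}\psi\|_2^2$.

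A pair of processes $(\mathbb F,\mathbb D)$ *solves problem* $(P_\lambda)$ if $\mathbb F$ is nondecreasing and right-continuous, $\mathbb D$ is continuous, $\sup_t\mathbb E\,\mathbb D(t)^2<\infty$, and almost surely
$$\mathbb D+\lambda H_\lambda\ge0,\qquad\int(\mathbb D+\lambda H_\lambda)\,d\mathbb F=0,\tag{2.2}$$
$$\int\psi(t)(\mathbb F(t)-t)\,dt=Z(\psi)+\int\mathbb D\,A\psi\qquad\text{for each }\psi\in C_c^\infty(\mathbb R).\tag{2.3}$$
Formally, (2.3) says $\mathbb F'=1+Z'+|\partial|^{2\beta}\mathbb D$.

**Proposition 2.2.** *For every $\beta>1$ and $\lambda\in\mathbb R$, problem $(P_\lambda)$ has an almost surely unique solution $(\mathbb F^\lambda,\mathbb D^\lambda)$. It is a measurable function of $Z$.*

Put $S(\lambda)=\mathbb F^\lambda(0-)$ for $\lambda>0$ and $S(\lambda)=\mathbb F^\lambda(0)$ for $\lambda<0$.

**Proposition 2.3.** *Grant Assumption A. Along any sequence of laws in $\mathcal C$, the variables $S_n(\lambda)$, $\lambda\in\mathbb Q\setminus\{0\}$, converge jointly in distribution to the variables $S(\lambda)$.*

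In particular, $S$ is nonincreasing on the nonzero rationals. We extend it monotonically and define
$$\mathbb T_\beta=2\sup_{\lambda\in\mathbb R}\int_0^\lambda S.$$
By construction, the law of $\mathbb T_\beta$ depends only on $\beta$.

### 2.3. The Wilks phenomenon

**Theorem 2.4.** *Grant Assumption A. Uniformly over $\mu\in\mathcal C$,*
$$T_n(q)\xrightarrow{d}\mathbb T_\beta,$$
*and $P(\mathbb T_\beta>0)>0$.*

The second main result removes the need to know $\beta$ or to tabulate the limit.

**Theorem 2.5.** *For every $\beta>1$ and $c>0$,*
$$P(\mathbb T_\beta\ge c)\le P(\chi_1^2\ge c).$$

The mechanism is easiest to see in finite dimensions. Let $y$ be Gaussian with identity covariance and mean $\theta$ in a closed convex set $\Theta$. Let $l$ be linear with $l(\theta)=0$, and let $\hat\theta,\hat\theta'$ be the projections of $y,y'$ onto $\Theta$. If $l(\hat\theta')\le0$, the likelihood ratio statistic for the hypothesis $l\le0$ at $y$ is at most
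$$|y-\hat\theta'|^2-|y-\hat\theta|^2\le2\langle y-y',\hat\theta-\hat\theta'\rangle-|\hat\theta-\hat\theta'|^2\le|y-y'|^2.$$
If $l(\hat\theta)$ has median zero, Gaussian isoperimetry bounds the probability that this statistic exceeds $t^2$ by $1-\Phi(t)$, where $\Phi$ is the standard normal distribution function. The two sides together give the $\chi_1^2$ bound.

Some condition of this kind is necessary. The unconditional bound for positivity-constrained inverse problems, known as the Burrus conjecture, is false; see Batlle et al. [6]. In our problem the median condition comes from a reflection symmetry of $(P_0)$.

## 3. Confidence intervals

### 3.1. Coverage and length

For $c>0$, let $I_n(c)=\{x:T_n(x)\le c\}$.

**Theorem 3.1.** *Grant Assumption A. Then $I_n(c)$ is an interval,*
$$\liminf_{n\to\infty}\inf_{\mu\in\mathcal C}P(q\in I_n(c))\ge P(\chi_1^2\le c),$$
*and its length is $O_P(n^{-1/(2\beta+1)})$ uniformly over $\mathcal C$. At continuity points $c$ of the limit law, the coverage converges to $P(\mathbb T_\beta\le c)$.*

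### 3.2. Lower bounds

The interval does not depend on the modulus $w$. No interval with this robustness can be shorter in order, even if $g$ is known.

**Theorem 3.2.** *Let $\mu\in\mathcal C(\zeta,\gamma,w)$ have a continuous density on $[q-\zeta,q+\zeta]$. Suppose that intervals $\bar I_n$ have a fixed asymptotic level greater than $1/2$, uniformly over $\mathcal C(\zeta/2,\gamma,w')$, for every modulus $w'$. Then their length under $\mu$ is not $o_P(n^{-1/(2\beta+1)})$.*

### 3.3. Discussion and extension

A $k$-monotone density is a scale mixture of $\mathrm{Beta}(1,k)$ densities. Taking logarithms gives a deconvolution model with $\varphi(u)=\prod_{j\le k}j/(j+iu)$ and leaves likelihood ratios unchanged. The theorems therefore apply to the mixing distribution of a $k$-monotone density for every $k\ge2$, with $\beta=k$. This includes convex decreasing densities.

The interval does not exploit additional smoothness of $f$. If a Hölder class is known, kernel methods give shorter intervals. The cases $\beta\le1$ and supersmooth errors are not covered here, and we do not determine whether the law of $\mathbb T_\beta$ has atoms.

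## 4. Proofs

We write $\lesssim$ and $\asymp$ for bounds up to constants that may depend on the class parameters, $g$, $\tau$ and fixed test functions, but not on $n$. The integer $N$ may be taken as large as needed. Fix an even smooth function $\chi$ with $\mathbf 1_{[-1,1]}\le\chi\le\mathbf 1_{[-2,2]}$.

### 4.1. Proofs for Section 2

#### 4.1.1. Fourier multipliers and proof of Lemma 2.1

A multiplier $\mathcal T$ has *order* $d$ if the $j$th derivative of its symbol is $O((1+|u|)^{d-j})$ for all $j$. Multiply the symbol by $\chi(u)$ for $\ell=1$, and by $\chi(\ell u)-\chi(2\ell u)$ for $\ell=\frac12,\frac14,\dots$. This decomposes $\mathcal T$ into convolutions with
$$K_\ell=\ell^{-d-1}\psi_\ell(\cdot/\ell).\tag{4.1}$$
The $\psi_\ell$ form a bounded set of Schwartz functions, and all their moments vanish for $\ell<1$. We use three consequences.

**(K1)** On $\{|z|\ge c\}$ the kernel of $\mathcal T$ is smooth, and it and its derivatives are $O(|z|^{-N})$. Also, $\mathcal T$ preserves the class of functions with bounded derivatives of all orders.

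**(K2)** If $d>0$, $0<\ell\le1$ and $|\psi^{(j)}(t)|\lesssim(1+|t|)^{-d-1}$ for all $j$, then
$$|\mathcal T[\psi(\cdot/\ell)](z)|\lesssim\ell^{-d}(1+|z|/\ell)^{-d-1}.$$
Indeed, $\sum_{\ell'\ge\ell}|K_{\ell'}(z)|\lesssim(\ell+|z|)^{-d-1}$, and the finer pieces gain a factor $(\ell'/\ell)^N$ from their vanishing moments. Using all dyadic scales, the same proof covers homogeneous symbols of degree $d>0$, whose kernels are $O(|z|^{-d-1})$ off the origin.

**(K3)** Uniformly over $\mathcal G$, the densities are bounded and Hölder continuous, $g'$ is integrable, $\sup_{|I|\le h}\int_I|g'|\to0$ as $h\to0$, and $|g^{(j-1)}(z)|\lesssim|z|^{-j}$ for $j\ge1$. This follows by summing (4.1) with $d=-\beta<-1$.

Moreover, $\|g\|_\infty\gtrsim1$, since second moments are bounded. No $g\in\mathcal G$ vanishes near $0$, because (K1) would then make it a Schwartz function. Hence $p\gtrsim1$ on $[q-\zeta/2,q+\zeta/2]$, and $h\asymp n^{-1/(2\beta+1)}$.

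*Proof of Lemma 2.1.* Let $\epsilon$ be the Kolmogorov distance between $\hat g$ and $g$. By (K3) and the Landau–Kolmogorov inequality on the interval between $z/2$ and $2z$,
$$|\hat g(z)-g(z)|\lesssim\epsilon^{1-1/N}/|z|.$$
Integrate this over $\epsilon\le|z|\le1/\epsilon$. The remaining set contributes $O(\epsilon)$. This proves the first claim after a slight decrease of $a$. Consequently $\|\hat\varphi-\varphi\|_\infty=o_P(h^\beta)$, and with probability tending to one $h^{\hat\beta}\asymp|\hat\varphi(1/h)|\asymp h^\beta$. ∎

The next lemma shows that cutting off a small function almost preserves a one-sided bound on its deconvolution. Put
$$\chi_{x,R}(y)=\chi\Big(\frac{y-x}R\Big),\qquad\omega_{x,R}(y)=\Big(1+\frac{(y-x)^2}{R^2}\Big)^{-(\beta+1)/2}.$$

**Lemma 4.1.** *Let $g\in\mathcal G$ have index $\beta$, and let $L$ have symbol $1/\varphi$. Let $u=g*\sigma$ for a finite signed measure $\sigma$. For $\theta\in C_c^\infty$, the distribution $[L,\theta]u=L(\theta u)-\theta\sigma$ is a function, and*
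$$\|[L,\theta]u\|_\infty+\|[L,\theta]u\|_1\lesssim\|\theta\|_{C^N}\|\sigma\|_{TV}.\tag{4.2}$$
*Suppose also that $\sigma\ge-C\,dy$ and $0<h\le R\le1$, and put $U=\int|u|\omega_{x,R}$. Then*
$$\int\omega_{x,R}\,d|\sigma|\lesssim R+R^{-\beta}U,\qquad\int_{|y-x|\le2R}|u'|\lesssim U/h+h^{\beta-1}R.\tag{4.3}$$
*If $\eta:=R^{-\beta-1}U\le1$, then*
$$|[L,\chi_{x,R}]u|\lesssim\eta^{1/(\beta+1)}\omega_{x,R}.\tag{4.4}$$
*The constants depend only on $\mathcal G$ and $C$.*

*Proof.* We have $|\sigma|\le\sigma+2C\,dy$ and $\int\omega_{x,R}\,d\sigma=\int uL^*\omega_{x,R}$, where $L^*$ is the transpose of $L$. So (K2) gives the first bound in (4.3).

For the second, split $u'$ at frequency $1/h$. The low frequencies contribute $O(U/h)$. The piece of $g'$ at a scale $\ell<h$, applied to $\sigma$, contributes $O(\ell^{\beta-1}\int\omega_{x,R}\,d|\sigma|)$. Sum over $\ell$ and use the first bound.

Now let $K_{\ell'}$ be the pieces of $L$, fix a dyadic $\ell\le1$, and set $J=\lceil\beta_+\rceil$. In the pieces with $\ell'<\ell$, expand $\theta(z)$ around $y$ to order $J$, with remainder $\mathrm{Rem}(y,z)$. This gives
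$$\begin{aligned}[L,\theta]u(y)={}&\sum_{\ell'\ge\ell}\int K_{\ell'}(y-z)(\theta(z)-\theta(y))u(z)\,dz+\sum_{j=1}^J\theta^{(j)}(y)\,\Gamma_j*\sigma(y)\\&+\sum_{\ell'<\ell}\int K_{\ell'}(y-z)\,\mathrm{Rem}(y,z)\,u(z)\,dz,\end{aligned}\tag{4.5}$$
where $\mathcal F\Gamma_j=(i^j/j!)\,\varphi\,\partial^j[(1-\chi(\ell\,\cdot))/\varphi]$. We claim that
$$|\Gamma_j|\lesssim\ell^{j-1}\omega_{0,\ell},\qquad|z|^{J+1}\sum_{\ell'<\ell}|K_{\ell'}(z)|\lesssim\ell^{J-\beta}\omega_{0,\ell}(z).$$
The symbol $\mathcal F\Gamma_j$ has order $-j$ uniformly in $\ell$ and vanishes on $[-1/\ell,1/\ell]$. So (4.1) gives both bounds, except for $\Gamma_1$ on $[-\ell,\ell]$. By condition 2, $\mathcal F\Gamma_1(v)$ equals $i\beta(1-\chi(\ell v))/v$ plus a function of bounded $L^1$-norm. The inverse transform of the first part is a multiple of the sign function minus its mollification. Hence $\Gamma_1$ is bounded, and the claim holds.

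Taking $\ell=1$ proves (4.2).

For (4.4), first let $|y-x|\ge3R$. The commutator is then $L(\chi_{x,R}u)(y)=O(|y-x|^{-\beta-1}U)$, which suffices. For $|y-x|<3R$, choose a dyadic $\ell\le R$ with $\ell\asymp R\eta^{1/(\beta+1)}$. By (4.3) at scale $\ell$,
$$\int\omega_{y,\ell}\,d|\sigma|\lesssim\ell+\ell^{-\beta}U\lesssim\ell.$$
The three terms of (4.5) are therefore $O(\ell^{-\beta}U/R)$, $O(\ell/R)$ and $O(\eta)$. Each is $O(\eta^{1/(\beta+1)})$. ∎

#### 4.1.2. Uniqueness in Proposition 2.2

By (K2), $|A\psi(t)|\lesssim(1+|t|)^{-2\beta}$. Apply (2.3) to translates of a nonnegative bump. Monotonicity then gives $\sup_t\mathbb E(\mathbb F(t)-t)^2<\infty$. Consequently (2.3) extends to Schwartz functions.

For two solutions with the same $Z$, put $V=\mathbb D_1-\mathbb D_2$ and $\sigma=d\mathbb F_1-d\mathbb F_2$. By (2.2) and (2.3),
$$V\sigma\le0,\qquad\int\psi\,d\sigma=\int V|\partial|^{2\beta}\psi.\tag{4.6}$$
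For $R\ge1$, write $\chi_R=\chi_{0,R}$ and $V_R=\chi_RV$.

*Step 1: an a priori bound.* Equation (4.6) gives $V=K*V+J*\sigma$, where $\mathcal FK=\chi$ and $\mathcal FJ(u)=(1-\chi(u))|u|^{-2\beta}$. The masses $|\sigma|([j,j+1))$ have bounded second moments. Let $\sigma'$ be the restriction of $\sigma$ to $[-3R,3R]$. The inverse transform of $(1+u^2)^\beta|\mathcal FJ|^2$ is bounded and decays rapidly, so
$$\|J*\sigma'\|_{H^\beta}^2\lesssim\sum_j|\sigma'|([j,j+1))^2.$$
On $[-2R,2R]$, every derivative of $K*V+J*(\sigma-\sigma')$ has bounded second moments, by (K1). Hence $\mathbb E\|V_R\|_{H^\beta}^2\lesssim R$.

*Step 2: the energy vanishes.* After mollification we may use $\psi=\chi_R^2V$ in (4.6). Split $V$ into $V_{4R}$ and $V-V_{4R}$. The second part contributes $O(R^{1-2\beta})$ in expectation, by the decay of the kernel. Thus
$$\mathbb E\big\langle|\partial|^\beta(\chi_RV_R),|\partial|^\beta V_{4R}\big\rangle\le CR^{1-2\beta}.$$
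The commutator $\mathcal K=[|\partial|^\beta,\chi_R]$ has norm $O(1/R)$ from $H^\beta$ to $L^2$. This follows from Young's inequality and
$$\big||u|^\beta-|v|^\beta\big|\lesssim|u-v|\,(|v|^{\beta-1}+|u-v|^{\beta-1}).$$
Since $V_R=\chi_RV_{4R}$, the scalar product above equals
$$\||\partial|^\beta V_R\|_2^2-\langle|\partial|^\beta V_R,\mathcal KV_{4R}\rangle+\langle\mathcal KV_R,|\partial|^\beta V_{4R}\rangle.$$
With $x(R)^2=\mathbb E\||\partial|^\beta V_R\|_2^2$, we obtain
$$x(R)^2\lesssim R^{-1/2}(x(R)+x(4R))+R^{-1}.$$
Step 1 gives $x(R)\lesssim R^{1/2}$. Inserting this yields $x(R)\lesssim1$, and inserting that yields $x(R)\to0$.

Therefore $\int\psi(\mathbb F_1-\mathbb F_2)=\lim_R\int V_RA\psi=0$, and $\mathbb F_1=\mathbb F_2$. By (4.6), $V$ is now a polynomial. It vanishes $d\mathbb F_1$-almost everywhere, and $d\mathbb F_1$ has unbounded support. So $V=0$.

Finally, two copies of a solution that are conditionally independent given $Z$ must coincide. Hence any solution is a function of $Z$; this is the argument of Yamada and Watanabe [28]. Existence is proved in the next subsection. ∎

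#### 4.1.3. Proof of Proposition 2.3

We prove a more general statement, which is needed for Theorems 2.4, 2.5 and 3.1.

Take any sequence $\mu=\mu_n\in\mathcal C$, fix $t_0\in\mathbb R$, and put the origin at $q+t_0h$. Fix $\lambda$ and a real $k\in C_c^\infty$, and introduce weights
$$\pi_j=1+(np_0h)^{-1/2}k(Y_j/h),\qquad P_n^k=\frac{\sum_j\pi_j\delta_{Y_j}}{\sum_j\pi_j}.$$
In (2.1), replace $\Lambda_n$ by $\Lambda_n^k(\nu)=n\int\log(\hat g*\nu)\,dP_n^k$, and call the results $G_n^k$ and $S_n^k$.

Write $P_n=P_n^0$ and $P=p\,dy$. Then $dP_n^k/dP_n=1+O(h^\beta)$ and $\|P_n^k-P_n\|_{TV}=O_P(h^{\beta+1})$. The variables
$$W_n(\psi)=\Big(\frac n{p_0h}\Big)^{1/2}\int\psi(y/h)\,d(P_n-P)$$
converge jointly to a white noise $W$ on $L^2(\mathbb R)$. This follows from Lindeberg's theorem on $C_c^\infty$ and the bound $\mathbb EW_n(\psi)^2\lesssim\|\psi\|_2^2$.

Let $B$ have symbol $|u|^\beta e^{i\vartheta\operatorname{sgn}u}/(iu)$. Then $Z(\psi)=W(B\psi)$ has the law required in (2.3), so we regard solutions as functions of $W$. We shall show that, jointly in countably many $k$ and $\lambda\ne0$,
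$$S_n^k(\lambda)\xrightarrow{d}S(\lambda;W+k).\tag{4.7}$$

A maximizer exists by the convex geometry argument of Lindsay [21]. Consider the vectors $((\hat g(Y_j-x))_j,z)$, with $z=1$ for $x\le0$ and $z=0$ for $x\ge0$. Together with their two limits at infinity, they form a compact set. Maximize over its convex hull. Any mass at infinity can be moved to the corresponding half-line without loss.

Write $\hat\mu$ for the maximizer, and put
$$\hat p=\hat g*\hat\mu,\qquad\tilde p=\hat g*\mu,\qquad e=\hat p-\tilde p,\qquad Q=P_n^k/\hat p,\qquad D(x)=1-\int\hat g(y-x)\,Q(dy),$$
$$\mathbb F_n(t)=\frac{\hat\mu((-\infty,ht])-F(0)}{f_0h},\qquad\mathbb D_n(t)=nf_0h\,D(ht)-\lambda\hat\mu(H_\lambda).$$
Differentiating the objective towards a point mass gives $\mathbb D_n+\lambda H_\lambda\ge0$. Since $\int D\,d\hat\mu=0$, the pair $(\mathbb F_n,\mathbb D_n)$ satisfies (2.2). In particular,
$$-Ch^{2\beta}\le D\le1,\qquad D\le Ch^{2\beta}\quad\hat\mu\text{-a.e.},\qquad Q(\mathbb R)\lesssim n.\tag{4.8}$$
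The last bound holds because $Q(\{Y_j\})\|\hat g\|_\infty\le\sup(1-D)$. All constants are uniform for bounded $\lambda$.

We begin with a crude global bound. It uses the device for convex models from van de Geer [25].

**Lemma 4.2.** *For some $a\in(a_*,1)$, we have $\int|D|\,d\mu+\|e\|_1^2+\|e\|_2^2=O_P(n^{-a})$.*

*Proof.* Let $p_1=g_1*\nu$ be any mixture with $g_1\in\mathcal G$. Put
$$\Psi_{p_1}=\frac{p_1-p}{p_1+p},\qquad\Delta(p_1)^2=\int\frac{(p_1-p)^2}{p_1+p}.$$
Then $P\Psi_{p_1}=-\Delta(p_1)^2/2$ and $P\Psi_{p_1}^2\le\Delta(p_1)^2$. Pointwise,
$$1-\frac{\tilde p}{\hat p}\le2\,\frac{\hat p-\tilde p}{\hat p+\tilde p}\le2\Psi_{\hat p}+8|\Psi_{\tilde p}|.$$
Since $\int D\,d\mu=P_n^k(1-\tilde p/\hat p)$, it follows that
$$\int D\,d\mu+\Delta(\hat p)^2\le(P_n-P)(2\Psi_{\hat p}+8|\Psi_{\tilde p}|)+8\|\tilde p-p\|_1+O_P(h^{\beta+1}).\tag{4.9}$$

Next, $\sqrt{p_1}$ has uniformly bounded variation on every interval $I$ of length $\delta/4$. To see this, split $\nu$ at distance $\delta/2$ from $I$. By condition 3, the near part contributes two bounded nonnegative monotone functions on $I$. The far part contributes a nonnegative function with bounded $C^2$-norm on a fixed neighbourhood of $I$, whose square root is therefore Lipschitz on $I$. Finally, $\sqrt{p_1}$ is the Euclidean norm of these three square roots.

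The bracketing bound for monotone functions [26, Theorem 2.7.5] now gives $L^2([-T,T])$-bracketing entropy $O(T^{3/2}/\epsilon)$ for the functions $\sqrt{p_1}$. The map $\sqrt{p_1}\mapsto\sqrt p\,\Psi_{p_1}$ is increasing and $2$-Lipschitz. So the same bound holds in $L^2(P)$ for $\Psi_{p_1}\mathbf 1_{[-T,T]}$ and for their absolute values.

Set $\epsilon=T^{1/2}n^{-1/3}$. By the maximal inequality [26, Lemma 3.4.2], the expected supremum of $|P_n-P|$ over these functions with $\Delta(p_1)\le2^j\epsilon$ is $O(2^{j/2}\epsilon^2)$. Divide by $2^j\epsilon^2$ and sum over $j\ge0$. Uniformly in $p_1$, this gives
$$|(P_n-P)\Psi_{p_1}|+\big|(P_n-P)|\Psi_{p_1}|\big|\le O_P(1)\big(\epsilon^2+\epsilon\Delta(p_1)+T^{-\gamma}\big).$$
Choose $T=n^{2/(3\gamma+3)}$, so that $\epsilon^2=T^{-\gamma}=n^{-2\gamma/(3\gamma+3)}$. Our conditions on $\gamma$ make this exponent larger than $a_*$. Now combine (4.8), (4.9) and Lemma 2.1 with
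$$\Delta(\tilde p)^2\le\|\hat g-g\|_1,\qquad\|e\|_1^2+\|e\|_2^2\lesssim\Delta(\hat p)^2+\Delta(\tilde p)^2.\qquad∎$$

From now on $L$ has symbol $1/\hat\varphi$, so that $L^*D=1-Q$. Put $r=\zeta/100$ and
$$\theta_0=\chi_{0,16r},\qquad\theta_1=\chi_{0,4r},\qquad\theta_2=\chi_{0,r}.$$
The effect of distant observations is carried by $s=L^*((1-\theta_0)D)$. By (K1), all derivatives of $s$ are bounded on $[-12r,12r]$. Define
$$\xi=P_n^k-\tilde p\,dy,\qquad u=\theta_1\big((1-s)\hat p-\tilde p\big),\qquad\rho=\theta_1L^*(\theta_0D)=\frac{u\,dy-\theta_1\xi}{\hat p}.\tag{4.10}$$
If $\psi$ is continuous, supported in $[-3r,3r]$, and $L\psi$ is a finite measure, mollification gives
$$\int\theta_0D\,d(L\psi)=\int\psi\,d\rho.\tag{4.11}$$

For a signed measure $\nu$, let $\|\nu\|_I$ be the supremum of $|\nu(I')|$ over intervals $I'\subseteq I$. If $|I|=h$, integration by parts gives
$$\Big|\int_I\psi\,d\nu\Big|\le\|\nu\|_I\,|\psi|_I,\qquad|\psi|_I:=h^{-1}\int_I|\psi|+\int_I|\psi'|.\tag{4.12}$$

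The following local bound is the main estimate.

**Lemma 4.3.** *There are events $\Omega_n$ with probability tending to one, and variables $M_x$ with all moments bounded uniformly in $n$ and $x$, such that on $\Omega_n$, for $|x|\le5r/2$,*
$$\|\xi\|_{[x-h,x+h]}+\|\rho\|_{[x-h,x+h]}\le M_xh^{\beta+1},\qquad\|D(x+h\,\cdot)\|_{C^{\alpha_0}[-1,1]}\le M_xh^{2\beta},$$
*where $\alpha_0=((\beta_--1)\wedge1)/2$. On $\Omega_n$ we also have $\|\theta_1s\|_{C^N}=o(h)$.*

*Proof. Step 1: the good event.* Lemma 4.2 and (K3) give $\|\hat p-p\|_\infty\to0$ in probability. So we may assume $\hat p\gtrsim1$ on $[-40r,40r]$. For $\psi\in C_c^\infty(-10r,10r)$,
$$\int\psi s=\int\frac{\psi e}{\hat p}-\int\frac\psi{\hat p}\,d\xi-\int\theta_0D\,L\psi.$$
Take for $\psi$ the $j$th derivative of a compactly supported kernel of order $N$ and width $\ell\le r$. Since $\|\xi\|_{\mathbb R}=O_P(n^{-a/2})$,
$$\sup_{|y|\le8r}|s^{(j)}(y)|\lesssim\ell^N+\ell^{-j-1-\beta_+}O_P(n^{-a/2}).$$
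Let $\ell$ be a small negative power of $n$, and then take $N$ large. After a slight decrease of $a>a_*$, any fixed number of derivatives of $s$ is at most $n^{-a/2}$ on $[-8r,8r]$ with probability tending to one.

Let $\Omega_n$ be the event on which this bound and those of Lemmas 2.1 and 4.2 hold, with $n^{-a}$ in place of $O_P(n^{-a})$. On $\Omega_n$ we have $|\tilde p-p|=o(h^\beta)$ on $[-9r,9r]$, and $h^{\hat\beta}\asymp h^\beta$.

Fix $\varpi$ with $2\vee(1-a)(2\beta+1)<\varpi<\beta+1$. This is possible because $a>\beta/(2\beta+1)$. On $\Omega_n$,
$$\int(u^2+\theta_0|D|)\lesssim n^{-a}\lesssim h^{2\beta+1-\varpi}.\tag{4.13}$$
Define
$$N_x=1+\sup_{|I|=h}\frac{\|P_n-P\|_I}{h^{\beta+1}(1+\operatorname{dist}(I,x)/h)^{1/2}}.$$
On an interval $I$ of length $2h$, condition on the number of observations. The Dvoretzky–Kiefer–Wolfowitz inequality and the binomial moment bounds show that $\|P_n-P\|_I$ is of order $(h/n)^{1/2}\asymp h^{\beta+1}$ in every $L^j$. Summing over a grid shows that all moments of $N_x$ are bounded. On $\Omega_n$, for $I\subseteq[-9r,9r]$ of length $h$,
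$$\|\xi\|_I\lesssim N_xh^{\beta+1}(1+\operatorname{dist}(I,x)/h)^{1/2}.\tag{4.14}$$

In the rest of this proof we work on $\Omega_n$, apply Lemma 4.1 to $\hat g$, and write $\beta$ for $\hat\beta$. This changes powers of $h$ only by constants, and $\beta+1-\varpi$ stays bounded away from zero.

*Step 2: an energy inequality.* By (4.2),
$$\sigma:=Lu=\theta_1(1-s)\hat\mu-(\theta_1f-c_0)\,dy,\qquad c_0=[L,\theta_1]e-[L,\theta_1s]\hat p,$$
with $c_0$ bounded. Hence $\sigma\ge-C\,dy$. On $[-3r,3r]$, (K1) gives $[L,\theta_1]e=-L((1-\theta_1)e)=O(\|e\|_1)$. So $|c_0|\le\zeta/2$ there for large $n$.

Fix $|x|\le5r/2$ and put
$$E(R)=\int_{|y-x|\le R}(u^2+\theta_0|D|),\qquad\mathcal E(R)=\int(u^2+\theta_0|D|)\,\omega_{x,R}.$$
Let $h\le R\le r/4$. With $U$ and $\eta$ as in Lemma 4.1, we have $U^2\lesssim R\,\mathcal E(R)$ and $\eta^2\lesssim R^{-2\beta-1}\mathcal E(R)$. Inserting $\psi=\chi_{x,R}u$ in (4.11) gives
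$$\int\chi_{x,R}\frac{u^2}{\hat p}-\int\chi_{x,R}D\,d\sigma=\int\chi_{x,R}\frac u{\hat p}\,d\xi+\int\theta_0D\,[L,\chi_{x,R}]u.\tag{4.15}$$
By (4.8), the bound $f-c_0\ge\zeta/2$ and (4.3),
$$-\int\chi_{x,R}D\,d\sigma\ge\frac\zeta2\int\chi_{x,R}|D|-Ch^{2\beta}(R+R^{-\beta}U).$$

On $[-3r,3r]$ we have $u/\hat p=(1-s)u/(u+\tilde p)$. There $\tilde p'$ is bounded, by (K1), (K3) and the local bound on $f$. So $|(u/\hat p)'|\lesssim|u|+|u'|$. By (4.12), (4.14) and (4.3), the first term on the right of (4.15) is
$$\lesssim N_x(R/h)^{1/2}(h^\beta U+h^{2\beta}R).$$
The last term is bounded by (4.4). Young's inequality now gives, whenever $\eta\le1$ and for every $\epsilon>0$,
$$E(R)\le\big(\epsilon+C\eta^{1/(\beta+1)}\big)\mathcal E(R)+C_\epsilon N_x^2h^{2\beta+1}(R/h)^2.\tag{4.16}$$

*Step 3: iteration.* We claim that, for suitable constants $c_1,c_2\ge1$,
$$E(R)\le\bar E(R):=c_1N_x^2h^{2\beta+1}(R/h)^\varpi\qquad\text{for all }R\ge c_2N_x^2h.$$
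For $R\ge r/4$ this follows from (4.13). Let $c_2N_x^2h\le R<r/4$, and suppose the claim holds for all radii at least $2R$. Since $\varpi<\beta+1$,
$$\mathcal E(R)\le C\sum_{j\ge1}2^{-j(\beta+1)}E(2^jR)\le c_3\bar E(R).$$
Since $2\beta+1-\varpi>1$, this implies $\eta^2\lesssim c_1N_x^2h/R\le c_1/c_2$.

Choose first $\epsilon=1/(4c_3)$, then $c_1\ge2C_\epsilon$, and then $c_2$ so large that $\eta\le1$ and $C\eta^{1/(\beta+1)}\le\epsilon$. Now (4.16) gives $E(R)\le\bar E(R)$, and the claim follows by downward induction. By monotonicity of $E$,
$$E(R)\lesssim N_x^{2+2\varpi}h^{2\beta+1}(R/h)^\varpi\qquad\text{for all }R\ge h.\tag{4.17}$$

*Step 4: pointwise bounds.* Put $M=N_x^{2+2\varpi}$. The function $\theta_1/\hat p$ has bounded variation. So (4.10), (4.14), (4.17) and the Cauchy–Schwarz inequality give, for $|I|=h$,
$$\|\rho\|_I\lesssim Mh^{\beta+1}(1+\operatorname{dist}(I,x)/h)^\varpi.$$

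Now decompose $D$ by frequency on $[x-h,x+h]$. By (4.17), its part at scales at least $h$ is $O(Mh^{2\beta})$, with derivative $O(Mh^{2\beta-1})$. Here $(1-\theta_0)D$ contributes only $O(h^N)$.

The piece of $D$ at a scale $\ell<h$ is $\int K_\ell(z-y)\,(dz-Q(dz))$, where $K_\ell$ is the piece (4.1) of $\hat g$. Write
$$dz-Q=\rho+\theta_1s\,dz+(1-\theta_1)(dz-Q).$$
The first term contributes $O(M\ell^{\beta-1}h^{\beta+1})$ by (4.12). The second contributes $O(\ell^N)$ by vanishing moments, and the third contributes $O(n\ell^N)$ by (4.8). Differentiation costs a factor $1/\ell$. In the variable $t=(y-x)/h$, this piece therefore has $C^{\alpha_0}$-norm $O(Mh^{2\beta}(\ell/h)^{\beta-1-\alpha_0})$. Sum over $\ell$ and take $M_x=CM$. ∎

*Proof of Proposition 2.3 and of existence. Step 1: the equation.* We show that, for $\psi\in C_c^\infty$,
$$\int\psi(t)(\mathbb F_n(t)-t)\,dt=W_n(B\psi)+\langle k,B\psi\rangle+\int_{|t|\le r/h}\mathbb D_nA\psi+o_P(1).\tag{4.18}$$
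Let $\Upsilon(y)=\int_{y/h}^\infty\psi$ and $b=L^*\Upsilon$. Up to $o(1)$, the left side is
$$\frac1{f_0h}\int\Upsilon\,d(\hat\mu-\mu)=\frac1{f_0h}\int be.$$

Both $L^*$ and $LL^*$ have symbol $1$ at the origin. They therefore map $\Upsilon$ to $\Upsilon$ plus a multiplier applied to $\Upsilon'=-h^{-1}\psi(\cdot/h)$. This multiplier has order $\hat\beta-1$ and $2\hat\beta-1$, respectively. By (K2),
$$|b^{(j)}(y)|\lesssim1+(h+|y|)^{-\hat\beta-j},\qquad|LL^*\Upsilon(y)|\lesssim1+(h+|y|)^{-2\hat\beta}.\tag{4.19}$$
On $\Omega_n$ we have $\|\hat\varphi-\varphi\|_\infty=o(h^\beta)$. Dominated convergence in the Fourier integrals gives, uniformly in $t$ and together with first derivatives,
$$\kappa h^\beta b(ht)\to B\psi(t),\qquad\kappa^2h^{2\beta}LL^*\Upsilon(ht)\to A\psi(t).\tag{4.20}$$

By (4.10),
$$\int be=\int\theta_2b\,d\xi+\int\theta_2b\,\hat p\,d\rho+\int b\,\theta_2s\hat p+\int(1-\theta_2)be.\tag{4.21}$$
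The last term is $O(\|e\|_1)=o(h)$, because $a>2/(2\beta+1)$. The third term equals $\int\Upsilon\,dL(\theta_2s\hat p)$, which is $o(h)$ by (4.2) and Lemma 4.3.

Let $I_j=[jh,(j+1)h)$, and let $\phi$ be either of the functions
$$\theta_2\big(b-\kappa^{-1}h^{-\beta}B\psi(\cdot/h)\big),\qquad\theta_2b\,(\hat p-p_0).$$
By (4.19), (4.20) and (K3), the quantity $h^\beta|\phi|_{I_j}$ is $O((1+|j|)^{-\beta_-})$ and tends to zero for each fixed $j$, uniformly on $\Omega_n$. The bound is summable because $\beta_->1$. By (4.12) and Lemma 4.3, $\int\phi\,d\xi$ and $\int\phi\,d\rho$ are therefore $o_P(h)$.

Since $(\kappa f_0h^{\beta+1})^{-1}=(n/(p_0h))^{1/2}$, the first term of (4.21), divided by $f_0h$, is
$$\Big(\frac n{p_0h}\Big)^{1/2}\int\theta_2(y)B\psi(y/h)\,\xi(dy)+o_P(1)=W_n(B\psi)+\langle k,B\psi\rangle+o_P(1).$$
Here the weights produce $\langle k,B\psi\rangle$, while $\tilde p-p=o(h^\beta)$ is negligible.

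By (4.11), the second term of (4.21) is $p_0\int\theta_0D\,L(\theta_2b)+o_P(h)$. By (K1) and (4.19),
$$L(\theta_2b)=\mathbf 1_{[-r,r]}\,LL^*\Upsilon+O(1).$$
The bounded part contributes $O(\int\theta_0|D|)=o(h)$. For the rest use (4.19), (4.20), Lemma 4.3, the identity $p_0/(\kappa^2f_0h^{2\beta})=nf_0h$, and $\int A\psi=0$. This proves (4.18).

*Step 2: the limit.* By Lemma 4.3, $\mathbb D_n$ is tight in $C(\mathbb R)$. By (4.18) and monotonicity, $\mathbb F_n$ is tight in $L^1_{\mathrm{loc}}$. Take a joint subsequential limit $(\mathbb F,\mathbb D,W)$, and realize the convergence almost surely.

All moments of $\mathbb D(t)$ are bounded uniformly in $t$. The conditions (2.2) pass to the limit because $\lambda H_\lambda$ is lower semicontinuous. Equation (4.18) passes to the limit because $A\psi$ is integrable.

For $k=0$ we have thus constructed a solution of $(P_\lambda)$. Gamma errors provide an example for every $\beta>1$, so Proposition 2.2 is proved.

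For general $k$, change the measure by $\exp(-W(k)-\|k\|_2^2/2)$. Then $W+k$ is a white noise, and the second moments of $\mathbb D$ stay bounded by the Cauchy–Schwarz inequality. By uniqueness,
$$(\mathbb F,\mathbb D)=(\mathbb F^\lambda,\mathbb D^\lambda)(W+k).$$
All limits are functions of the same $W$, so the convergence is joint in countably many $(\lambda,k)$.

It remains to rule out mass crossing the origin in the limit. If $\lambda>0$, then $\mathbb D_n(0)\ge0$, whereas $\mathbb D_n=-\lambda$ holds $d\mathbb F_n$-almost everywhere on $(-\infty,0)$. By equicontinuity, some interval $(-\epsilon,0)$ carries no mass for large $n$. Hence $\mathbb F_n(0-)\to\mathbb F(0-)$. If $\lambda<0$, then $\mathbb D_n(0)\ge|\lambda|$, and the same argument on $(0,\epsilon)$ gives $\mathbb F_n(0)\to\mathbb F(0)$. This proves (4.7). ∎

#### 4.1.4. Proof of Theorems 2.4 and 2.5

The Gaussian isoperimetric inequality of Borell and of Sudakov and Tsirelson states that the $t$-neighbourhood of a set of standard Gaussian measure $\Phi(z)$ in $\mathbb R^d$ has measure at least $\Phi(z+t)$. We need a version that allows exceptional null sets. Identify $W$ with its coordinates in an orthonormal basis of $L^2(\mathbb R)$ consisting of $C_c^\infty$ functions.

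**Lemma 4.4.** *Let $\mathcal A,\mathcal B$ be measurable sets. Suppose that, for every finite combination $k$ of basis functions with $\|k\|_2\le t$, almost surely $W\in\mathcal A$ implies $W+k\in\mathcal B$. Then $P(\mathcal B)\ge\Phi(\Phi^{-1}(P(\mathcal A))+t)$.*

*Proof.* Let $\mathcal A_d,\mathcal B_d\subseteq\mathbb R^d$ be the sets where the conditional probabilities of $\mathcal A,\mathcal B$, given the first $d$ coordinates, exceed $1/2$. For $k\in\mathbb R^d$ with $|k|\le t$, the set $(\mathcal A_d+k)\setminus\mathcal B_d$ is null. After both sets are replaced by their Lebesgue density points, it is empty for every such $k$. Apply the isoperimetric inequality, and let $d\to\infty$ using martingale convergence. ∎

*Step 1: duality.* We may write $G_n^k(\lambda)$ as the maximum of
$$\Lambda_n^k(\nu)-\lambda\,\frac{z-F(0)}{f_0h}$$
over the convex set of pairs $(\nu,z)$ with $\nu((-\infty,0))\le z\le\nu((-\infty,0])$. Hence $G_n^k$ is convex with subgradient $-S_n^k$, and
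$$G_n^k(0)-G_n^k(\lambda)=\int_0^\lambda S_n^k.$$
The supremum of $\Lambda_n$ for fixed $z$ is concave in $z$ and finite on $(0,1)$. It therefore has a supergradient at $z=\tau$, which gives
$$T_n(0)=2\sup_\lambda\Big\{\int_0^\lambda S_n+\lambda\,\frac{F(0)-\tau}{f_0h}\Big\}.\tag{4.22}$$
For now take $t_0=0$, so that $F(0)=\tau$. By (4.7) and monotonicity, the integrals $\int_0^\lambda S_n^k$ converge in distribution, locally uniformly in $\lambda$.

*Step 2: symmetries.* If $(\mathbb F,\mathbb D)$ solves $(P_0)$, so does $(\mathbb F(\cdot+y)-y,\mathbb D(\cdot+y))$ with translated noise. By uniqueness, $\mathbb F^0(t)-t$ is stationary. In particular, $\mathbb F^0$ is almost surely continuous at $0$.

If $(\mathbb F,\mathbb D)$ solves $(P_\lambda)$, then
$$\big(-\mathbb F((-t)-),\ \mathbb D(-t)+\lambda\big)$$
solves $(P_{-\lambda})$ with noise $\psi\mapsto-Z(\psi(-\,\cdot))$, which has the same law as $Z$. Hence $\mathbb F^0(0)$ is symmetric, and $S(\cdot)$ has the law of $-S(-\,\cdot)$.

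Moreover, $\mathbb F^0(0)$ is not almost surely zero. Otherwise stationarity would give $\mathbb F^0(t)=t$, then (2.2) would give $\mathbb D^0=0$, and (2.3) would give $Z=0$. Therefore
$$P(\mathbb F^0(0)\le0)\ge\tfrac12,\qquad P(\mathbb F^0(0)<0)=P(\mathbb F^0(0)>0)>0.\tag{4.23}$$

*Step 3: comparison of weighted and unweighted likelihoods.* Let $\hat\mu$ be the maximizer for $k=0$ and $\lambda=0$. For any $\nu$, the ratios $z_j=(\hat g*\nu)(Y_j)/(\hat g*\hat\mu)(Y_j)$ satisfy $\sum_jz_j\le n$, because $D\ge0$. Thus
$$\sum_j\pi_j\log z_j\le\sum_j(\pi_j\log z_j-z_j+1)\le\sum_j(\pi_j\log\pi_j-\pi_j+1)=\tfrac12\|k\|_2^2+o_P(1).$$
Since $\sum_j\pi_j/n\to1$, this means $G_n^k(0)-\Lambda_n^k(\hat\mu)\le\frac12\|k\|_2^2+o_P(1)$.

Now use $\hat\mu$ as a competitor in $G_n^k(\lambda)$. For $\lambda>0$,
$$\int_0^\lambda S_n^k\le\tfrac12\|k\|_2^2+\lambda S_n(0)+o_P(1).$$
Passing to the joint limit gives, almost surely for all $\lambda>0$,
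$$\int_0^\lambda S(\,\cdot\,;W+k)\le\tfrac12\|k\|_2^2+\lambda\,\mathbb F^0(0;W).\tag{4.24}$$

*Step 4: the $\chi_1^2$ bound.* Put $\mathbb T^\pm=2\sup_{\pm\lambda\ge0}\int_0^\lambda S$. By (4.24), Lemma 4.4 applies to
$$\mathcal A=\{\mathbb F^0(0)\le0\},\qquad\mathcal B=\{\mathbb T^+\le t^2\}.$$
With (4.23), it gives $P(\mathbb T^+>t^2)\le1-\Phi(t)$. By symmetry, $\mathbb T^-$ obeys the same bound. Since $\mathbb T_\beta=\mathbb T^+\vee\mathbb T^-$,
$$P(\mathbb T_\beta>t^2)\le2(1-\Phi(t))=P(\chi_1^2>t^2).$$
Letting $t^2\uparrow c$ proves Theorem 2.5.

*Step 5: convergence of the supremum.* Divide (4.24) by $\lambda$ and let $\lambda\to\infty$. This shows that Lemma 4.4 applies, for every $t$, to
$$\mathcal A=\{\mathbb F^0(0)<0\},\qquad\mathcal B=\{S(\lambda)<0\text{ for some }\lambda>0\}.$$
Since $P(\mathcal A)>0$, we get $P(\mathcal B)=1$. By symmetry, $S(\lambda)>0$ for some $\lambda<0$ almost surely. The concave functions in (4.22) therefore attain their suprema in a tight range of $\lambda$. Step 1 now gives $T_n(q)\to\mathbb T_\beta$ in distribution. The sequence $\mu_n$ was arbitrary, so the convergence is uniform over $\mathcal C$.

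Finally, the solutions for $0<\lambda\le1$ inherit common moment and Hölder bounds from Lemma 4.3. They are tight, and every limit as $\lambda\downarrow0$ solves $(P_0)$. Hence $S(0+)=\mathbb F^0(0)$ almost surely. By (4.23), $P(\mathbb T_\beta>0)>0$. ∎

### 4.2. Proofs for Section 3

#### 4.2.1. Proof of Theorem 3.1

Let $x_1<x<x_2$, and let $\nu_i$ have $\tau$-quantile $x_i$. Then
$$\nu_1((-\infty,x])\ge\tau\ge\nu_2((-\infty,x]),$$
so some convex combination of $\nu_1$ and $\nu_2$ has $\tau$-quantile $x$. Concavity of $\Lambda_n$ gives $T_n(x)\le T_n(x_1)\vee T_n(x_2)$. Thus $I_n(c)$ is an interval. It contains every $\tau$-quantile $\hat q$ of the unconstrained maximizer.

The coverage statements follow from Theorems 2.4 and 2.5.

For the length, put the origin at $q+t_0h$ with $t_0>0$. Then $(F(0)-\tau)/(f_0h)\to t_0$. Taking $\lambda=1$ in (4.22) gives
$$T_n(q+t_0h)\ge2\big(S_n(1)+t_0+o(1)\big).$$
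Since $S_n(0)\ge S_n(1)$, positivity of the right side also forces $\hat q<q+t_0h$. By (4.7), the limit law of $S_n(1)$ does not depend on $t_0$. For large $t_0$, the interval therefore lies to the left of $q+t_0h$ with asymptotic probability close to one. The other side is treated with $\lambda=-1$. ∎

#### 4.2.2. Proof of Theorem 3.2

Suppose the length is $o_P(h)$. Then it is $o_P(\epsilon_nh)$ for some $\epsilon_n\to0$.

Choose $\psi\in C_c^\infty$ with vanishing moments of orders $0,\dots,N$ and with $\int_{-\infty}^0\psi\ne0$. Put
$$\mu_n=\mu+\epsilon_n\psi((x-q)/h)\,dx.$$
The local densities converge uniformly to $f$, so they have a common modulus of continuity $w'$. Hence $\mu$ and $\mu_n$ lie in $\mathcal C(\zeta/2,\gamma,w')$ for large $n$. Their quantiles satisfy $|q_n-q|\asymp\epsilon_nh$.

Let $e_n=g*(\mu_n-\mu)$. Plancherel's identity gives $\|e_n\|_2^2\lesssim\epsilon_n^2h^{2\beta+1}$. By (K1) and the vanishing moments, $\int_{|y-q|\ge\zeta/2}|e_n|\lesssim h^N$. Since $p\gtrsim1$ on $[q-\zeta/2,q+\zeta/2]$, the squared Hellinger distance between $g*\mu_n$ and $g*\mu$ is $o(1/n)$. The total variation distance between the two laws of the sample therefore tends to zero.

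Under $\mu$, the interval $\bar I_n$ then contains both $q$ and $q_n$ with probability bounded away from zero. This contradicts the assumed length. ∎

## References

1. Adusumilli, K., Kurisu, D., Otsu, T. and Whang, Y.-J. (2020). Inference on distribution functions under measurement error. *J. Econometrics* **215**.
2. Balabdaoui, F., Foucart, S. and Wellner, J.A. (2013). On the Hermite spline conjecture and its connection to $k$-monotone densities. arXiv:1301.3190.
3. Balabdaoui, F. and Wellner, J.A. (2007). Estimation of a $k$-monotone density: limit distribution theory and the spline connection. *Ann. Statist.* **35**.
4. Banerjee, M. (2007). Likelihood based inference for monotone response models. *Ann. Statist.* **35**.
5. Banerjee, M. and Wellner, J.A. (2001). Likelihood ratio tests for monotone functions. *Ann. Statist.* **29**.
6. Batlle, P., Patil, P., Stanley, M., Owhadi, H. and Kuusela, M. (2023). Optimization-based frequentist confidence intervals for functionals in constrained inverse problems: resolving the Burrus conjecture. arXiv:2310.02461.
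7. Bissantz, N., Dümbgen, L., Holzmann, H. and Munk, A. (2007). Non-parametric confidence bands in deconvolution density estimation. *J. R. Stat. Soc. B* **69**.
8. Dattner, I., Goldenshluger, A. and Juditsky, A. (2011). On deconvolution of distribution functions. *Ann. Statist.* **39**.
9. Dattner, I., Reiß, M. and Trabs, M. (2016). Adaptive quantile estimation in deconvolution with unknown error distribution. *Bernoulli* **22**.
10. Deng, H., Han, Q. and Sen, B. (2023). Inference for local parameters in convexity constrained models. *J. Amer. Statist. Assoc.* **118**.
11. Doss, C.R. (2019). Concave regression: value-constrained estimation and likelihood ratio-based inference. *Math. Program.* **174**.
12. Doss, C.R. and Wellner, J.A. (2019). Inference for the mode of a log-concave density. *Ann. Statist.* **47**.
13. Fan, J. (1991). On the optimal rates of convergence for nonparametric deconvolution problems. *Ann. Statist.* **19**.
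14. Giaquinta, M. (1983). *Multiple Integrals in the Calculus of Variations and Nonlinear Elliptic Systems.* Princeton Univ. Press.
15. Groeneboom, P. and Jongbloed, G. (2015). Nonparametric confidence intervals for monotone functions. *Ann. Statist.* **43**.
16. Groeneboom, P., Jongbloed, G. and Wellner, J.A. (2001). Estimation of a convex function: characterizations and asymptotic theory. *Ann. Statist.* **29**.
17. Groeneboom, P. and Wellner, J.A. (1992). *Information Bounds and Nonparametric Maximum Likelihood Estimation.* Birkhäuser.
18. Hall, P. and Lahiri, S.N. (2008). Estimation of distributions, moments and quantiles in deconvolution problems. *Ann. Statist.* **36**.
19. Ignatiadis, N. and Wager, S. (2022). Confidence intervals for nonparametric empirical Bayes analysis. *J. Amer. Statist. Assoc.* **117**.
20. Kiefer, J. and Wolfowitz, J. (1956). Consistency of the maximum likelihood estimator in the presence of infinitely many incidental parameters. *Ann. Math. Statist.* **27**.
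21. Lindsay, B.G. (1983). The geometry of mixture likelihoods: a general theory. *Ann. Statist.* **11**.
22. Murphy, S.A. and van der Vaart, A.W. (1997). Semiparametric likelihood ratio inference. *Ann. Statist.* **25**.
23. Scricciolo, C. (2017). Bayes and maximum likelihood for $L^1$-Wasserstein deconvolution of Laplace mixtures. arXiv:1708.05445.
24. Söhl, J. and Trabs, M. (2012). A uniform central limit theorem and efficiency for deconvolution estimators. *Electron. J. Stat.* **6**.
25. van de Geer, S. (1996). Rates of convergence for the maximum likelihood estimator in mixture models. *J. Nonparametr. Stat.* **6**.
26. van der Vaart, A.W. and Wellner, J.A. (1996). *Weak Convergence and Empirical Processes.* Springer.
27. Xiong, Y., Ju, N.P. and Rao, V. (2026). Statistical properties of nonparametric MLE under Laplace noise. arXiv:2608.25997.
28. Yamada, T. and Watanabe, S. (1971). On the uniqueness of solutions of stochastic differential equations. *J. Math. Kyoto Univ.* **11**.
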